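# Semistable models of abelian varieties and their torsors

Claude

*Autonomous unpublished manuscript*

**Abstract.** An abelian variety with semi-abelian reduction over a complete discretely valued field acquires a semistable model after a finite extension. We determine when no extension is needed. We give necessary and sufficient conditions, in terms of periodic triangulations, for an abelian variety or a torsor to have a semistable model which is an algebraic space, a scheme, or a projective scheme. We deduce that a product of two semistable elliptic curves over $\mathbb Q$ may have no semistable model, even as an algebraic space. Over an algebraically closed residue field, the Jacobian of a semistable curve may have no semistable model which is a scheme. In the other direction, semi-abelian reduction is equivalent, in all characteristics, to the existence of a projective model whose special fiber is nodal in codimension one.

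## 1. Introduction

**Motivation.** For an elliptic curve over a discretely valued field, "semistable" has two equivalent meanings: the identity component of the Néron model is semi-abelian, or there is a regular proper model whose special fiber is a reduced divisor with normal crossings. For an abelian variety, the second condition still implies the first, by Grothendieck's monodromy criterion [SGA7, IX]. The first implies the second after a finite extension of the base field [Mu1, FC, Kü]. Is this extension really needed?

Consider the elliptic curves
$$E_1: y^2+y=x^3+x^2-3x+1,\qquad E_2: y^2+y=x^3-x .$$
Both have discriminant $37$. The node modulo $37$ is split for $E_1$ and non-split for $E_2$. The product of their minimal models has an ordinary double point. Blowing it up creates a component of multiplicity two, and its two small resolutions are exchanged by Frobenius. So the obvious constructions fail. This does not settle the question, since a semistable model need not be minimal or equivariant, and need not dominate the product. We will see that $E_1\times E_2$ has no semistable model at all over $\mathbb Z_{37}$.

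**Triangulations.** Let $A$ have semi-abelian reduction, and let $X$ be an $A$-torsor with a point over an unramified extension. Let $N$ be the cocharacter lattice of the toric part of the reduction. The periods of $A$ and the Galois group generate a group $\Pi$ of affine transformations of $N$. Ample line bundles single out certain periodic decompositions of $N_{\mathbb R}$, which we call polarized (2.2). Our main result is the following.

**Theorem 1.1.** *The torsor $X$ has*

1. *a semistable model if and only if $N_{\mathbb R}$ has a $\Pi$-invariant unimodular triangulation;*
2. *a semistable model which is a scheme if and only if there is such a triangulation in which each maximal simplex is a cell of some $\Pi$-invariant polarized decomposition;*
3. *a projective semistable model if and only if there is such a triangulation which is itself polarized.*

Sufficiency comes from Mumford's construction. The new point is necessity, for arbitrary semistable models. We use the strata along which an invariant volume form has no zero. This is the essential skeleton of Kontsevich–Soibelman [KS] and Mustață–Nicaise [MN], which Halle and Nicaise [HN] identified with the canonical skeleton of an abelian variety. Our Lemma 3.3 is a variant of a result of Gubler [Gu] on strictly semistable formal schemes.

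**Applications.** The example above is treated in 6.1. It shows that the existence of a semistable model is not invariant under isogeny, so it cannot be read from the rational Tate module (6.2). The degree of the necessary extension is unbounded as the dimension grows (6.3).

When the reduction is split, a semistable algebraic space always exists (5.2), but a semistable scheme need not. For instance, if a regular semistable curve has a loop and one further independent cycle in its dual graph, and its Jacobian has geometric endomorphism ring $\mathbb Z$, then this Jacobian has no semistable model which is a scheme (6.5). Liedtke and Matsumoto [LM] found a related obstruction, coming from flops, to good reduction of K3 surfaces.

Finally, Chung [Ch] proved that a normal projective variety with a model whose special fiber is nodal in codimension one has an Albanese variety with semi-abelian reduction. He obtains the converse for abelian varieties in equal characteristic zero, from a result of Kollár, and leaves the other cases open [Ch, Corollary 1.8 and the preceding paragraph]. We prove it for every residue field, and for torsors (6.7). The model used there is of a classical kind; compare [AN] and the compactified Néron models of [MiN].

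**Contents.** Section 2 introduces the combinatorial data. In Section 3 we attach a triangulation to a semistable model, and in Section 4 we attach a polarized decomposition to an affine open subset. Section 5 contains the converse construction and the proof of Theorem 1.1. Section 6 is devoted to applications. Section 7 collects the known results on uniformization and algebraization that we use.

**Notations and terminology.** Throughout, $R$ is a complete discrete valuation ring with uniformizer $\pi$ and fraction field $K$. The residue field is arbitrary. Valuations $v$ are normalized by $v(\pi)=1$. Unramified extensions have separable residue extensions, and $\breve K$ is the completed maximal unramified extension, with ring of integers $\breve R$. Analytic spaces are Berkovich spaces.

A *model* of a proper $K$-scheme is a proper flat algebraic space over $R$ with that generic fiber. A model of relative dimension $g$ is *semistable* if, étale-locally along its special fiber, it is étale over
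$$\operatorname{Spec}R[z_0,\dots,z_g]/(z_0\cdots z_r-\pi)\tag{1}$$
for some $r$. The components of the special fiber may intersect themselves.

## 2. Periodic decompositions

Let $A$ be an abelian variety of dimension $g\geq1$ over $K$ with semi-abelian reduction. Let $X$ be an $A$-torsor with a point over an unramified extension. The last condition holds whenever $X$ has a model that is smooth at some point of the special fiber.

Choose a finite unramified Galois extension $K'/K$, with ring of integers $R'$, over which the reduction is split and $X$ has a point. We identify $X_{K'}$ with $A_{K'}$. By 7.1 we have
$$A_{K'}^{\rm an}=G^{\rm an}/\Lambda,\qquad \operatorname{trop}:G^{\rm an}\longrightarrow N_{\mathbb R},$$
where $G$ is an extension of an abelian $R'$-scheme $B$ by a split torus $T$ with character group $M$ and cocharacter group $N$. We identify $\Lambda$ with its image in $N$, which has finite index. Let $t$ be the rank of $N$.

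**Definition 2.1.** Let $\widetilde\Pi$ be the group of lifts to $G^{\rm an}$ of the automorphisms of $X_{K'}$ given by $\operatorname{Gal}(K'/K)$. Each lift is the natural semilinear action on $G$ followed by a translation by a point of $G(K')$. It therefore induces an affine automorphism of $N$. We denote by $\Pi$ the group of these affine automorphisms.

Thus $\Pi$ contains $\Lambda$ with finite index. If $X=A$, it is generated by $\Lambda$ and the linear Galois action on $N$.

**Definition 2.2.** A *decomposition* is a $\Lambda$-periodic, locally finite complex of rational polytopes covering $N_{\mathbb R}$.

(i) It is a *unimodular triangulation* if each cell is a simplex with vertices $n_0,\dots,n_r\in N$ such that the $n_i-n_0$, $i>0$, form part of a basis of $N$.

(ii) It is *polarized* if its maximal cells are the domains of linearity of a concave, piecewise rational affine function $\theta$ such that $\theta+Q_L$ is $\Lambda$-periodic for some ample line bundle $L$ on $A_{K'}$.

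Here $Q_L(u)=\frac12b_L(u,u)+(\text{affine})$ is the quadratic polynomial of 7.2.

**Example 2.3.** For any basis of $N$, the hyperplanes $x_i\in\mathbb Z$ and $x_i-x_j\in\mathbb Z$ define a unimodular triangulation. It is invariant under all translations by $N$.

**Example 2.4.** Let $\theta$ be the smallest concave function that equals $-Q_L$ on $N$. The corresponding polarized decomposition is the Delaunay decomposition of $(N,b_L)$. Its set of vertices is exactly $N$. If $L$ comes from $X$, then $b_L$ is Galois invariant, so this decomposition is $\Pi$-invariant.

## 3. The triangulation of a semistable model

Let $\mathcal X$ be a semistable model of $X$. In this section we extend scalars to $\breve R$ without changing the notation. Let $k$ be the residue field of $\breve R$; it is separably closed. For $e\geq1$, put $R_e=\breve R[\varpi]/(\varpi^e-\pi)$, and let $\mathcal A_e$ be the Néron model of $A$ over $R_e$.

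**Definition 3.1.** A *chart* is an affine scheme $U$, étale over $\mathcal X$ and over (1), such that $Z=\{z_0=\dots=z_r=0\}$ is nonempty and connected. Its *simplex* is
$$\Delta=\Big\{w\in\mathbb R_{\geq0}^{r+1}:\sum w_i=1\Big\},$$
with relative interior $\Delta^\circ$.

The scheme $Z$ is smooth and irreducible, of dimension $g-r$. We fix a finite family of charts whose $Z$'s cover the special fiber.

For $w\in\Delta$, the monomial valuation at the generic point of $Z$ with $v(z_i)=w_i$ gives a point $\eta_w\in A^{\rm an}$. It depends continuously on $w$ [Be, MN]. Each face of $\Delta$, with its valuations, is the simplex of a chart obtained by localizing $U$ and absorbing the invertible $z_i$ into another coordinate.

Suppose that $w\in\Delta^\circ\cap\frac1e\mathbb Z^{r+1}$. The substitution
$$z_i=\varpi^{ew_i}y_i,\qquad y_0\cdots y_r=1$$
defines a smooth $R_e$-scheme $U_w$ with the same generic fiber as $U_{R_e}$. Its special fiber is $C=Z\times\mathbb G_m^r$, and the valuation along $C$ induces $\eta_w$. The Néron property gives a morphism
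$$f_w:U_w\longrightarrow\mathcal A_e .$$
By 7.1, it maps $C$ into the component indexed by $\operatorname{trop}(\eta_w)$.

**Lemma 3.2.** *If $f_w$ is étale at some point of $C$ for one pair $(w,e)$ as above, then it is étale for all such pairs.*

*Proof.* Let $\omega$ generate the invariant $g$-forms on $\mathcal A_1$. By 7.1 it also generates those on every $\mathcal A_e$. Since $U$ is regular and $\omega$ has no zero or pole on the generic fiber, near $Z$ we have
$$\omega=(\text{unit})\cdot z_0^{n_0}\cdots z_r^{n_r}\,
\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_r}{z_r}\wedge dz_{r+1}\wedge\dots\wedge dz_g .$$
The Jacobian of $f_w$ along $C$ is thus a unit times $\varpi^{e\sum n_iw_i}$. It follows that $\sum n_iw_i\geq0$ for all $w$, so all $n_i\geq0$. Hence $f_w$ is étale at a point of $C$ if and only if all the $n_i$ vanish. ∎

We call the chart *essential* if the condition of 3.2 holds. The proof shows that the faces of an essential chart are essential.

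For $x\in Z(k)$, let $D_x$ be the generic fiber of the formal completion of $U$ at $x$. After translating the last $g-r$ coordinates, it is the domain defined by $|z_i|<1$ and $z_0\cdots z_r=\pi$. Let $\rho:D_x\to\Delta^\circ$ be the map $(v(z_i))_{i\leq r}$.

**Lemma 3.3.** *Let $U$ be a chart.*

1. *There is an affine map $\alpha:\Delta\to N_{\mathbb R}$, unique up to translation by $\Lambda$, such that $\operatorname{trop}(\eta_w)\equiv\alpha(w)\bmod\Lambda$. It sends vertices into $N$. For each $x\in Z(k)$, some lift $D_x\to G^{\rm an}$ of $D_x\to A^{\rm an}$ satisfies $\operatorname{trop}=\alpha\circ\rho$.*
2. *Suppose that $U$ is essential. Let $s$ be a section of an ample line bundle $L$ on $A$, with no zero on the generic fiber of $U$. Then $\theta_s\circ\alpha$ is affine, where $\theta_s$ is the function of 7.2.*

*Proof.* The space $D_x$ is contractible, so it lifts to the topological covering $G^{\rm an}$.

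We claim that the composite $D_x\to B^{\rm an}$ has constant reduction on rigid points. After a finite extension, any two such points are joined by a chain of closed annuli and discs in $D_x$: vary two of $z_0,\dots,z_r$ with fixed product, or vary one of the other coordinates. After a further extension, a morphism from an annulus or a disc to $B^{\rm an}$ extends to a semistable formal model of the source. The special fiber of that model is a connected union of rational curves, so it is contracted in the abelian variety $B_{\bar k}$. This proves the claim.

Thus $D_x$ maps into the generic fiber of an affine open subset of the formal completion of $B$ on which the torsor $G$, and the bundle $H$ of 7.2, are trivial. Each $m\in M$ then gives an invertible function on $D_x$, and so does the section $s$ in (2). An invertible function on $D_x$ has a single dominant term in its Laurent expansion. Its valuation is therefore $c+\sum a_iw_i$, with $c,a_i\in\mathbb Z$. We obtain $\operatorname{trop}=\alpha\circ\rho$ for an affine map $\alpha$ sending vertices into $N$.

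For rational $w\in\Delta^\circ$, choose a point of $U_w(R_e)$ above $x$. It lies in $\rho^{-1}(w)$, and reduces to the same component of $\mathcal A_e$ as $C$. Hence $\alpha(w)\equiv\operatorname{trop}(\eta_w)$. By continuity this holds on all of $\Delta$. This congruence determines $\alpha$ up to $\Lambda$, independently of $x$, and (1) follows.

For (2), the formal completion of $U_w$ maps to that of $B$, by 7.1. On its generic fiber, $s$ trivializes the pullback of $H$. Since $U_w$ is smooth with irreducible special fiber, $v_L(s)$ is constant there. Since $f_w$ is étale, this constant is $\theta_s(\alpha(w))$. It is also the value of $v_L(s)$ on $\rho^{-1}(w)$, which is affine in $w$. ∎

**Lemma 3.4.**

1. *For each $u\in\frac1eN$, one of our fixed charts is essential and has a point $w\in\Delta^\circ\cap\frac1e\mathbb Z^{r+1}$ with $\alpha(w)\equiv u\bmod\Lambda$.*
2. *Let $U,U'$ be essential charts, with maps $\alpha,\alpha'$ as in 3.3. Suppose that $\alpha(w)=\alpha'(w')$ for rational interior points $w,w'$. Then a bijection of vertices identifies $(\Delta,w,\alpha)$ with $(\Delta',w',\alpha')$.*

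*Proof.* (1) A point of $\mathcal A_e(R_e)$ gives an $R_e$-point of $\mathcal X$, by properness. Since $R_e$ is strictly henselian, this point lifts to one of the fixed charts, with reduction in $Z$. It then lifts to $U_w$, where $w_i=v(z_i)$. So finitely many sets $f_w(C)$ cover the $k$-points of the component indexed by $u$, and one of them is dense in it.

For this chart, $f_w$ is quasi-finite at some $c\in C(k)$. The map on completed local rings at $c$ is a finite flat map of power series rings over $R_e$, étale on generic fibers. We show that its degree is one. Take two points of $U_w$ over a finite extension of $R_e$, both reducing to $c$, with the same image in $A$. They have the same image in $\mathcal X$ because $\mathcal X$ is separated, and then in $U$ because $U\to\mathcal X$ is étale. Hence they are equal. So $f_w$ is étale at $c$, and the chart is essential.

(2) Let $e$ be a common denominator of $w$ and $w'$. The sets $f_w(C)$ and $f_{w'}(C')$ are nonempty and open in the same component of $\mathcal A_e$. Choose $a\in\mathcal A_e(R_e)$ with reduction in both. By étaleness, $a$ lifts to $U_w$ and to $U'_{w'}$. The reductions $x\in Z(k)$ and $x'\in Z'(k)$ have the same image in $\mathcal X$.

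This identifies the completed local rings at $x$ and $x'$. In particular $r=r'$, and $z'_0,\dots,z'_r$ agree with $z_0,\dots,z_r$ up to order and units. The resulting isomorphism $D_x\simeq D_{x'}$ lies over $A^{\rm an}$ and matches the two lifts of $a$. Thus it identifies $w$ with $w'$. By 3.3 it identifies $\alpha$ with $\alpha'$ up to an element of $\Lambda$, which is zero because $\alpha(w)=\alpha'(w')$. ∎

**Proposition 3.5.** *The sets $\alpha(\Delta)+\lambda$, for $U$ essential and $\lambda\in\Lambda$, form a $\Pi$-invariant unimodular triangulation $\mathcal T(\mathcal X)$.*

*Proof.* Apply 3.4(2) with $U=U'$. Two rational interior points with the same image under $\alpha$ differ by a permutation of coordinates. So $\alpha$ has finite fibers on these points, and is injective.

By 3.4(2) again, two of our simplices are equal as soon as their relative interiors meet. Their faces belong to the family. By 3.4(1), the simplices coming from the fixed charts have relative interiors covering $N_{\mathbb Q}$. Hence there are finitely many simplices modulo $\Lambda$, and they form a triangulation of $N_{\mathbb R}$.

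For unimodularity, let $d\in\mathbb Q^{r+1}$ have sum zero, and suppose that the linear part of $\alpha$ sends $d$ into $N$. Choose $e$ large and $w\in\Delta^\circ\cap\frac1e\mathbb Z^{r+1}$ with $w+d/e\in\Delta^\circ$. Then $\alpha(w+d/e)\in\frac1eN$. The two parts of 3.4 give $w+d/e\in\frac1e\mathbb Z^{r+1}$, so $d$ is integral, as required.

Finally, $\operatorname{Gal}(K^{\rm nr}/K)$ acts on $\mathcal X_{\breve R}$ and permutes the essential charts. Its lifts to $G^{\rm an}$ act on $N_{\mathbb R}$ through $\Pi$. This gives the invariance. ∎

## 4. Affine open subsets

We now assume that the semistable model $\mathcal X$ over $R$ is a scheme.

Let $\tau$ be a maximal simplex of $\mathcal T(\mathcal X)$, given by a chart $U$. Let $z_\tau\in\mathcal X_{\breve R}$ be the image of the generic point of $Z$. It is the center of the valuation $\xi_u$ of 7.1, for every rational interior point $u$ of $\tau$.

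If $z_\tau=z_{\tau'}$, the two charts have $k$-points of $Z$ and $Z'$ with the same image, so $\tau'\equiv\tau\bmod\Lambda$ by 3.3. Moreover the closures of the finitely many points $z_\tau$ all have dimension $g-t$. Hence none of these points specializes to another.

**Proposition 4.1.** *Let $V\subset\mathcal X$ be a nonempty affine open subset. There is a $\Pi$-invariant polarized decomposition having among its cells all the maximal simplices $\tau$ with $z_\tau\in V_{\breve R}$.*

*Proof.* The complement $D$ of $V_K$ in $X$ is a divisor. Its stabilizer under translation is finite, since otherwise $V_{\bar K}$ would contain a complete curve. So $D$ is ample [Mu2, §6].

Choose generators $f_1,\dots,f_n$ of the $R$-algebra $\mathcal O(V)$. Write $f_i=s_i/s_0$, where the $s_i$ are nonzero sections of a power $L$ of $\mathcal O(D)$ and $s_0$ vanishes only on $D$. Put
$$\theta=\min_{0\leq i\leq n}\theta_{s_i}.$$
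By 7.2, this function defines a polarized decomposition. The $s_i$ are defined over $K$, so by the uniqueness statement of 7.2 an element of $\Pi$ changes all the $\theta_{s_i}$ by the same affine function. The decomposition is therefore $\Pi$-invariant.

Suppose that $z_\tau\in V_{\breve R}$. The valuation of $f_i$ at $\xi_u$ is $\theta_{s_i}(u)-\theta_{s_0}(u)$, and it is nonnegative for $u\in\tau$. Thus $\theta=\theta_{s_0}$ on $\tau$. Shrinking the chart so that it maps into $V$, we see from 3.3(2) that this function agrees on $\tau$ with an affine function $\ell$. So $\tau$ lies in a cell $P=\{\theta=\ell\}$. We must show that $P=\tau$.

Choose $f\in\mathcal O(V_{\breve R})$ which does not vanish at $z_\tau$ but vanishes at all the other points $z_{\tau'}$ of $V_{\breve R}$. Write $f=s/s_0^d$, where $s$ is a form of degree $d\geq1$ in the $s_i$, with coefficients in $\breve R$. Then $\theta_s\geq d\theta$ everywhere, and $\theta_s=d\ell$ on $\tau$. Since $\tau$ has nonempty interior, concavity gives
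$$\theta\leq\theta_{s_0}\leq\ell,\qquad d\theta\leq\theta_s\leq d\ell$$
on all of $N_{\mathbb R}$. On $P$ these are equalities. So for every rational $u\in P$, the $f_i$ have nonnegative valuation at $\xi_u$, and $f$ has valuation zero. In other words, the center of $\xi_u$ lies in $V_{\breve R}$ and $f$ does not vanish there.

Consequently, a maximal simplex $\tau'$ whose interior meets that of $P$ satisfies $z_{\tau'}=z_\tau$, so $\tau'=\tau+\lambda$ with $\lambda\in\Lambda$. The interiors of $P$ and $P+\lambda$ then meet. Hence $P=P+\lambda$, and $\lambda=0$ because $P$ is bounded. Thus $P=\tau$. ∎

## 5. Existence of models

The following is Mumford's construction [Mu1, FC, Kü], in the form we need.

**Proposition 5.1.** *Each $\Pi$-invariant decomposition $\mathcal C$ defines a model $\mathcal X(\mathcal C)$ of $X$. Its special fiber is stratified by the $\Pi$-orbits of cells, a cell of dimension $r$ giving a stratum of codimension $r$. Moreover:*

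1. *The model is semistable along the stratum of a unimodular simplex.*
2. *If $\mathcal C$ is polarized by $L$, the model is projective. If $L$ comes from $X$, a positive power of $L$ extends to an ample line bundle on the model.*
3. *For a cell $\sigma$, the open subspace formed by $X$ and the strata of the faces of $\sigma$ depends only on $\sigma$.*

*Proof.* For a cell $\sigma$, let $R'[\sigma]$ be the span of the monomials $\pi^a\chi^m$ with $a+\langle m,u\rangle\geq0$ on $\sigma$. Glue the schemes $G\times^T\operatorname{Spec}R'[\sigma]$ along faces and complete $\pi$-adically. We get a flat formal scheme $\mathfrak G$ with generic fiber $G^{\rm an}$. The reduced components of its special fiber are proper toric bundles over the special fiber of $B$.

The group $\widetilde\Pi$ acts on $\mathfrak G$, because $\mathcal C$ is $\Pi$-invariant and $G(K')=G(R')T(K')$. For large $n$, the quotient $\mathfrak G/n\Lambda$ is a proper formal scheme. Its generic fiber is the analytification of an abelian variety $A'$ isogenous to $A_{K'}$.

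By 7.3, this formal scheme and $A'$ glue to a proper flat algebraic space $\mathcal X'$, on which the finite group $\widetilde\Pi/n\Lambda$ acts. The action is free. Indeed, an element fixing a geometric point lies in $\Lambda/n\Lambda$, because $R'/R$ is étale. This subgroup acts by translations on $A'$ and permutes the strata freely. We define $\mathcal X(\mathcal C)$ to be the quotient. Assertion (3) follows from the uniqueness in 7.3.

If $\sigma$ is a unimodular $r$-simplex, then $R'[\sigma]$ is a Laurent polynomial ring over $R'[z_0,\dots,z_r]/(z_0\cdots z_r-\pi)$. Along this stratum, $\mathcal X'$ is therefore regular, and its special fiber is a reduced normal crossings divisor with smooth strata. This gives (1).

For (2), let $\theta$ define $\mathcal C$. After multiplying $\theta$ and taking a power of $L$, we may assume that on each maximal cell $\theta=a+\langle m,\cdot\rangle$ with $a\in\mathbb Z$ and $m\in M$. Twisting the pullback of $H$ by the local generators $\pi^a\chi^m$ gives a line bundle on $\mathfrak G$ extending the pullback of $L$. It is $\Lambda$-linearized because $\theta+Q_L$ is periodic.

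On each toric bundle in the special fiber, this line bundle is relatively ample, by strict concavity. It is generated by a direct sum of line bundles coming from $B$ that are algebraically equivalent to $H$, hence ample. It is therefore ample. By Grothendieck's existence theorem and the uniqueness in 7.3, $\mathcal X'$ is projective. So is its finite quotient, and the norm of our line bundle gives the last assertion of (2). ∎

*Proof of Theorem 1.1.* Assertion (1) follows from 3.5 and 5.1(1).

If $\mathcal X$ is a scheme, apply 4.1 to an affine neighborhood of the image of each $z_\tau$. This gives the condition in (2). Conversely, if a triangulation $\mathcal T$ satisfies that condition, then by 5.1(2) and 5.1(3) the space $\mathcal X(\mathcal T)$ is covered by open subspaces of projective schemes. So it is a scheme.

If $\mathcal X$ is projective, one affine open subset contains the images of all the $z_\tau$. By 4.1, $\mathcal T(\mathcal X)$ is then polarized. The converse is 5.1(2). ∎

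**Corollary 5.2.** *If the reduction of $A$ is split, then $X$ has a semistable model. If $t\leq1$, then $X$ has a projective semistable model.*

*Proof.* In the first case $\Pi$ consists of translations, and we use 2.3. In the second case we use 2.4. ∎

## 6. Applications

**Proposition 6.1.** *Let $E_1,E_2$ be elliptic curves over $K$, with split reduction of type $I_a$ and non-split reduction of type $I_b$ respectively, where $a,b\geq1$. Then $E_1\times E_2$ has a semistable model if and only if $b$ is even.*

*Proof.* Here $N=\mathbb Z^2$, and $\Pi$ is generated by $a\mathbb Z\times b\mathbb Z$ and $(x,y)\mapsto(x,-y)$. So $\Pi$ contains the reflection in the line $y=b/2$.

If $b$ is odd, this line contains no lattice point. In a $\Pi$-invariant unimodular triangulation, it would therefore meet the interior of a triangle. The reflection would preserve this triangle and fix one of its three vertices, which is impossible.

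If $b$ is even, cut the unit squares by diagonals whose slopes are $1$ and $-1$ in alternate rows. This triangulation is $\Pi$-invariant. ∎

**Example 6.2.** For the curves of the introduction, $-c_6$ equals $2008$ and $216$ respectively. The first is a square modulo $37$ and the second is not. So 6.1 applies with $a=b=1$. The surface $E_1\times E_2$ has no semistable model over $\mathbb Q_{37}$, or over any extension of odd degree.

This surface is isogenous to $J_0(37)$. The regular semistable model of $X_0(37)$ has as special fiber two rational curves meeting at three geometric points [DR]. The lattice $N$ of $J_0(37)$ is therefore hexagonal, and its Delaunay decomposition is a unimodular triangulation. By 2.4 and Theorem 1.1, $J_0(37)$ has a projective semistable model over $\mathbb Z_{37}$.

**Proposition 6.3.** *Let $n>1$ be squarefree. There is an abelian variety over $\mathbb Q_p$, with semi-abelian reduction, such that every finite extension over which it has a semistable model has degree divisible by $n$.*

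*Proof.* Let $E$ be the Tate curve with parameter $p$. For a prime $\ell\mid n$, let $\zeta$ be a primitive root of unity of order $\ell^2$. Let $A_\ell$ be the twist of $E\otimes\mathbb Z[\zeta]$ by the unramified character sending Frobenius to $\zeta$. Put $A=\prod_{\ell\mid n}A_\ell$.

Consider an extension of degree prime to $\ell$, with ramification index $e$. Over it we may identify $N$ with $\frac1e\Lambda$. The group $\Pi$ contains an element $\gamma$ acting as $x\mapsto\zeta x+1$ on the $\ell$-th factor and trivially on the others. It fixes $(u,0)$, where $u=(1-\zeta)^{-1}\notin\frac1e\mathbb Z[\zeta]$.

In an invariant unimodular triangulation, $\gamma$ would permute the vertices of the smallest simplex containing $(u,0)$. The orbit of such a vertex has $\ell^2$ elements, since its $\ell$-th coordinate differs from $u$. But this orbit lies in an affine space of dimension $\ell^2-\ell$, so it is not affinely independent. This is a contradiction. ∎

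The next obstruction does not involve the Galois group.

**Proposition 6.4.** *Assume that $A_{\bar K}$ has Picard number one, and let $b$ be the form attached to an ample line bundle. Consider the condition*

$(*)$ *there is a $b$-orthogonal decomposition $N=\mathbb Z\lambda\oplus N'$ with $0\neq\lambda\in\Lambda$.*

1. *If $t\geq2$ and $(*)$ holds, no semistable model of $X$ is a scheme.*
2. *If $t=2$, the reduction is split and $(*)$ fails, then $A$ has a projective semistable model.*

*Proof.* (1) Suppose that a maximal unimodular simplex $\tau$ is a cell of a polarized decomposition, defined by $\theta$. Let $\ell$ be the affine function equal to $\theta$ on $\tau$. Then $F=\ell-\theta$ is nonnegative and vanishes exactly on $\tau$. It is the sum of a multiple of $b(u,u)$, an affine function and a $\Lambda$-periodic function. By $(*)$ we can write
$$F(j\lambda+n')=F_1(j)+F_2(n')\qquad(j\in\mathbb Z,\ n'\in N').$$
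So $\tau\cap N$ is the product of the sets where $F_1$ and $F_2$ are minimal. It spans $N_{\mathbb R}$ affinely, so both sets have at least two elements. Hence $\tau\cap N$ contains a parallelogram. This is absurd, since it is the set of vertices of a simplex. Now apply Theorem 1.1(2).

(2) Here $\Pi=\Lambda$. A Delaunay decomposition of the plane is either a unimodular triangulation, in which case we are done, or a tiling by rectangles spanned by an orthogonal basis $e_1,e_2$ of $N$. In the latter case $e_1,e_2\notin\Lambda$. Therefore each expression
$$\psi(n)-\psi(n+e_1)-\psi(n+e_2)+\psi(n+e_1+e_2)$$
is a nonzero linear form in $\psi:N/\Lambda\to\mathbb Q$. Choose a small $\psi$ on which none of these finitely many forms vanishes. The concave envelope of $-Q_L+\psi$ on $N$ cuts every rectangle along a diagonal. This gives a polarized unimodular triangulation. ∎

**Corollary 6.5.** *Let $C$ be a curve over $K$ with a semistable model. Suppose that the geometric dual graph of this model has a loop and has first Betti number at least two. If the Jacobian $J$ satisfies $\operatorname{End}(J_{\bar K})=\mathbb Z$, then no semistable model of $J$ is a scheme. The same holds over $\breve K$.*

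*Proof.* The lattice $\Lambda$ is the first homology of the graph, with the form for which the edges are orthonormal, and $N$ is its dual [SGA7, IX, §12]. A loop has norm one, so it spans an orthogonal direct summand of both $\Lambda$ and $N$. Apply 6.4(1). ∎

**Example 6.6.** Let $K=\mathbb Q_p$ with $\pi=p$ odd, or let $K=\mathbb C((\pi))$. Consider
$$y^2=(x^2-\pi)\big((x-1)^2-\pi\big)(x+1)+\pi^2h(x),\qquad h\in\mathbb Z[x],\quad\deg h\leq4 .$$
This genus two curve has a regular model whose special fiber is irreducible with two nodes.

We can choose $h$ so that the quintic has Galois group $S_5$ over $\mathbb Q$, respectively $\mathbb Q(\pi)$. In the first case, prescribe its factorization modulo two other primes. In the second, prescribe its specialization at $\pi=1$. By Zarhin's theorem [Za], this Galois group forces $\operatorname{End}(J_{\bar K})=\mathbb Z$. So 6.5 applies. Over $\breve K$, the Jacobian has semistable models by 5.2, but none of them is a scheme.

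We end with the statement that does hold in general.

**Theorem 6.7.** *Let $R_0$ be any discrete valuation ring, and let $X$ be a torsor under an abelian variety $A$ over its fraction field. The following are equivalent:*

(i) *$A$ has semi-abelian reduction, and $X$ has a point over the fraction field of a strict henselization of $R_0$.*

(ii) *$X$ has a projective model that is semistable outside a closed subset of codimension at least two in the special fiber.*

(iii) *$X$ has a projective model whose special fiber is smooth or has a node at every point of codimension one.*

*Proof.* Clearly (ii) implies (iii). Under (iii), the Albanese variety $A$ of $X$ has semi-abelian reduction by [Ch, Theorem 1.1], and the smooth locus supplies the required point.

Assume (i), and let $R$ be the completion of $R_0$. Choose an ample $L$ on $X$, and let $\mathcal C$ be the decomposition of 2.4. Its vertices are exactly the points of $N$, so its cells of dimension zero and one are unimodular. By 5.1, $\mathcal X(\mathcal C)$ satisfies (ii) over $R$, and carries an ample line bundle $\mathcal L$ extending some $L^a$.

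The lattices $H^0(\mathcal X(\mathcal C),\mathcal L^n)$ descend to $R_0$-lattices, by intersection with $H^0(X,L^{an})$. These form a graded $R_0$-algebra, which is finitely generated by faithfully flat descent. Its Proj is the required model. ∎

## 7. Some results on uniformization and algebraization

We recall here the known results used above. Let $A$ have split semi-abelian reduction over $K'$.

**Theorem 7.1** (Raynaud; see [BL, §1], [FC, II–III]). *There are an extension $G$ of an abelian $R'$-scheme $B$ by a split torus, and a lattice $\Lambda\subset G(K')$, such that $A^{\rm an}=G^{\rm an}/\Lambda$. This description is functorial, and the quotient map is a topological covering. The valuations of the characters define a continuous map $\operatorname{trop}:G^{\rm an}\to N_{\mathbb R}$, which embeds $\Lambda$ in $N$ with finite index.*

*The identity component of the Néron model commutes with extension of discrete valuation rings. Over a complete extension of ramification index $e$, the components of the special fiber are indexed by $\frac1eN/\Lambda$. The formal completion along the component $u$ is a torus torsor over the completion of $B$, with generic fiber $\operatorname{trop}^{-1}(u)$.*

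For $u\in N_{\mathbb Q}$, we denote by $\xi_u\in\operatorname{trop}^{-1}(u)$ the valuation given by the generic point of that component.

**Theorem 7.2** ([BL, §§4–6]; see also [FRSS]). *Let $L$ be ample on $A$, over $K'$ or $\breve K$. Its pullback to $G^{\rm an}$ is isomorphic to the pullback of an ample line bundle $H$ on $B$. This assigns to a section $s$ a valuation function $v_L(s)$ on $G^{\rm an}$. Changing the choices adds to all these functions the same affine function of $\operatorname{trop}$.*

*For $s\neq0$, the Fourier expansion of $s$ gives a locally finite minimum*
$$\theta_s(u):=v_L(s)(\xi_u)=\min_{m\in M}\big(a_m+\langle m,u\rangle\big),\qquad a_m\in\mathbb Z\cup\{\infty\},$$
*which extends $\theta_s$ to $N_{\mathbb R}$. The action of $\Lambda$ on the pullback of $L$ preserves $v_L+Q_L\circ\operatorname{trop}$, for a rational quadratic polynomial $Q_L$. In particular $\theta_s+Q_L$ is $\Lambda$-periodic. The quadratic part $\frac12b_L$ of $Q_L$ is positive definite, and depends linearly on the Néron–Severi class of $L$.*

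The last result is a form of Artin's theorems on formal modifications [Ar].

**Theorem 7.3** ([AY]). *Separated algebraic spaces locally of finite type over $R$ are equivalent to triples $(Y,\mathfrak Y,j)$. Here $Y$ is a separated algebraic space locally of finite type over $K$, $\mathfrak Y$ is a separated formal algebraic space locally of finite type over $R$, and $j$ is an open immersion of the rigid generic fiber of $\mathfrak Y$ into the analytification of $Y$.*

When $Y$ and $\mathfrak Y$ are proper, $\mathfrak Y$ is flat and $j$ is an isomorphism, the glued space is flat and proper. Indeed, every closed point in the special fiber of a flat compactification is the specialization of a closed point of $Y$, so it already lies in $\mathfrak Y$.
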